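\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1}}

\begin{document}

\begin{center}
{\LARGE\bfseries The Martin boundary of percolation and of\\[2mm] the Ising model on a hyperbolic group}\\
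\bigskip
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{quote}
We show that the Ancona-Gouëzel-Lalley inequalities hold for Bernoulli percolation and for the Ising model on every non-elementary hyperbolic group, in a range of parameters which extends strictly beyond the critical point. In this range, the Martin boundary of either model is Hölder equivalent to the visual boundary. For percolation, the visual boundary also parametrises the minimal conformal measures on configurations with a distinguished end. As applications, we describe the incipient infinite cluster and construct the boundary correlation functions of the Ising model.
\end{quote}

\section{Introduction and statement of main results}

Martin's construction attaches a boundary to a positive kernel $\tau$ on a group $G$: one adds to $G$ the pointwise limits of the functions $\tau(\,\cdot\,,y)/\tau(o,y)$ as $y\to\infty$. If $\tau$ is the Green function of a finitely supported random walk and $G$ is hyperbolic, then the result is the visual boundary $\partial G$. This is due to Ancona (\cite{An}), and was extended to the spectral radius of symmetric walks by Gouëzel and Lalley (\cite{GL,Go}). Behind these results are two inequalities, which say that $\tau$ is almost multiplicative along geodesics and that its cross-ratios converge exponentially fast. Bispo and Stadlbauer (\cite{BiSt}, see also Shwartz \cite{Sh}) showed that independence of the increments is not needed. They proved both inequalities for group extensions of Gibbs-Markov maps and deduced that $\partial G$ parametrises the minimal conformal measures.

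It is natural to ask how much dependence this picture tolerates. In all of the above, the kernel is the resolvent of a positive operator, and the proofs use its potential theory. The basic kernels which are not given in this way are the two-point functions of statistical mechanics. They are still sums over paths, but two pieces of a path now interact whenever they are close in space, however far apart they are in time. On $\mathbb{Z}^d$, their asymptotics below the critical point are the subject of Ornstein-Zernike theory (\cite{CI,CIV}). For percolation in the hyperbolic plane, Benjamini and Schramm (\cite{BS}) determined the phase diagram, and Lalley (\cite{La}) analysed the decay of connection probabilities and the dimension of limit sets. For general hyperbolic graphs, Hutchcroft (\cite{Hu}) proved that the two-point function of percolation defines a bounded operator on $\ell^2$ beyond the critical point; an extension to all non-amenable quasi-transitive graphs is given in the preprint \cite{OA}. These results do not identify the Martin boundary. The aim of this article is to do so, with no assumption on the dimension or on the generating set.

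\medskip
Throughout, $G$ is a non-elementary word hyperbolic group with identity $o$. We fix a Cayley graph with respect to a finite symmetric generating set, and write $E$ for its edge set, $d$ for its metric, $|x|:=d(o,x)$ and $(x\cdot y)_z$ for the Gromov product, omitting $z$ if $z=o$. For $p\in(0,1)$, we consider two models. In \emph{percolation}, each edge is independently open with probability $p$, the law of the set $\omega$ of open edges is $\PP_p$, and $\tau(x,y):=\PP_p(x\con y)$ is the probability that an open path joins $x$ and $y$. In the \emph{Ising model}, $\tau(x,y):=\av{\sigma_x\sigma_y}$ is the spin correlation with free boundary conditions and no external field, at the inverse temperature $\beta$ given by $\tanh\beta=p$. In both cases, set
\[ p_c:=\sup\Big\{p:\sum_x\tau(o,x)<\infty\Big\},\qquad p_2:=\sup\Big\{p:\sum_x\tau(o,x)^2<\infty\Big\}. \]
Then $p_c$ is the usual critical point (see \cite{DT}), and $p_2$ is the analogue of the inverse spectral radius. For percolation, we can work under a weaker, geometric condition. Let $q(k)$ be the probability that an open path in $\{w:|w|\geq k\}$ joins two vertices $u,v$ with $(u\cdot v)=0$.

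\begin{defn}
For percolation, $p$ is called admissible if $q(k)\to0$ as $k\to\infty$. For the Ising model, $p$ is called admissible if $p\leq p_2$.
\end{defn}

The first condition is a uniform version of the requirement, studied in \cite{Cz}, that each end of a cluster has a single limit point. In both models, every $p\leq p_2$ is admissible and $p_c<p_2$ (Propositions \ref{prop:superexp} and \ref{prop:decay}). So our results cover the subcritical phase, the critical point and an interval of supercritical parameters.

\begin{maintheorem}\label{thm:A}
In both models, the following holds for each admissible $p$.
\begin{enumerate}
\item \textbf{Ancona inequality.} For each $D\geq0$ there is $C>0$ such that $(x\cdot y)_z\leq D$ implies
\[ \tau(x,z)\,\tau(z,y)\leq\tau(x,y)\leq C\,\tau(x,z)\,\tau(z,y). \]
\item \textbf{Gouëzel-Lalley inequality.} There are $C,n_0>0$ and $\lambda\in(0,1)$ such that
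\[ \left|\frac{\tau(x,y)\,\tau(x',y')}{\tau(x,y')\,\tau(x',y)}-1\right|\leq C\lambda^n \]
whenever $n:=\frac12\big(d(x,y')+d(x',y)-d(x,x')-d(y,y')\big)\geq n_0$.
\end{enumerate}
The constants are uniform on compact sets of admissible parameters.
\end{maintheorem}

The bound for paths which avoid a large ball is obtained, for $p\leq p_2$, from the random barriers of Gouëzel (\cite{Go}). The remaining steps of \cite{GL,BiSt} use decompositions at first visits and cones of harmonic functions or measures, and have to be replaced. Part (i) follows from a deterministic lemma on paths (Lemma \ref{lem:detour}). For part (ii), we show that two independent copies of the model can exchange their far endpoints, except on a set of exponentially small weight. For the Ising model this is done by the switching lemma. For percolation, the exchange takes place at common cut points, which are relatives of the break points in \cite{CI}.

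As in \cite{BiSt}, the role of harmonic functions is taken by measures. Let $\Omega^*$ be the space of pairs $(\omega,\e)$, where $\e$ is an end of an infinite cluster of $\omega$. Changing finitely many edges does not change the set of ends, so it makes sense to open or close an edge of $(\omega,\e)$. We call a measure $\nu$ on $\Omega^*$ \emph{conformal} if opening a closed edge multiplies $\nu$ by $p/(1-p)$ and if $\nu(x\con\e)<\infty$ for all $x$. A non-zero conformal measure is \emph{minimal} if each conformal measure below it is a multiple of it. The second result is a Poisson-Martin representation for percolation.

\begin{maintheorem}\label{thm:B}
Consider percolation with admissible $p$. As $y\to\xi\in\partial G$, the measures $\PP_p/\tau(o,y)$, with $y$ in the role of the distinguished end, converge on local events to a conformal measure $\nu_\xi$, under which $\e$ converges to $\xi$ almost everywhere. Each conformal measure is equal to $\int\nu_\xi\,dm(\xi)$ for a unique finite measure $m$ on $\partial G$. In particular, $\xi\mapsto\nu_\xi$ is a bijection from $\partial G$ to the minimal conformal measures with $\nu(o\con\e)=1$.
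\end{maintheorem}

Local events are defined in Section \ref{sec:AGL}. Now return to both models, set $\K(x,y):=\tau(x,y)/\tau(o,y)$, and let the \emph{Martin boundary} $\mathcal{M}_p$ be the set of pointwise limits of $\K(\,\cdot\,,y)$ as $|y|\to\infty$. With $\Delta$ the degree of the graph, we equip it with the metric $\sum_x(2\Delta)^{-|x|}|\log f(x)-\log g(x)|$.

\begin{maintheorem}\label{thm:C}
In both models and for each admissible $p$, the limit $\K(x,\xi):=\lim_{y\to\xi}\K(x,y)$ exists for all $\xi\in\partial G$. The map $\partial G\to\mathcal{M}_p$, $\xi\mapsto\K(\,\cdot\,,\xi)$ is a bijection, and it is Hölder continuous together with its inverse.
\end{maintheorem}

For percolation on a surface group with its standard generators, this determines $\mathcal{M}_p$ for every $p$. It is a circle below the uniqueness threshold $p_u$ and a point from $p_u$ on (Proposition \ref{prop:planar}). For general $G$, we do not determine the largest range in which Theorem \ref{thm:C} holds.

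We give two applications. The first concerns Kesten's incipient infinite cluster (\cite{Ke}), in the size-biased form used in \cite{HJ}. The second provides the boundary correlation functions of the Ising model, which have been studied numerically on hyperbolic tessellations as a model of holography (\cite{As,ON}).

\begin{maintheorem}\label{thm:D}
\begin{enumerate}
\item For percolation at $p_c$, there is a unique probability measure $m$ on $\partial G$ with $d(x_*m)=\K(x,\cdot)\,dm$ for all $x\in G$. For each event $A$ which depends on finitely many edges,
\[ \lim_{p\uparrow p_c}\frac{\sum_y\PP_p(A,\,o\con y)}{\sum_y\PP_p(o\con y)}=\int\nu_\xi(A,\,o\con\e)\,dm(\xi). \]
\item For the Ising model with $p\leq p_2$ and distinct $\xi_1,\dots,\xi_{2k}\in\partial G$, the limit
\[ W(\xi_1,\dots,\xi_{2k}):=\lim_{y_1\to\xi_1,\dots,y_{2k}\to\xi_{2k}}\frac{\av{\sigma_{y_1}\cdots\sigma_{y_{2k}}}}{\tau(o,y_1)\cdots\tau(o,y_{2k})} \]
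exists. The function $W$ is positive and locally Hölder continuous, and for $g\in G$,
\[ W(\xi_1,\dots,\xi_{2k})=W(g\xi_1,\dots,g\xi_{2k})\prod_i\K(g^{-1},\xi_i). \]
\end{enumerate}
\end{maintheorem}

\section{Two-point functions on hyperbolic groups}

Fix an integer $\delta\geq1$ such that, for all $u,v,w,z\in G$,
\begin{equation}\label{eq:hyp}
(u\cdot w)_z\geq\min\{(u\cdot v)_z,(v\cdot w)_z\}-\delta .
\end{equation}
We use the following standard consequences (see \cite{GH}). Each geodesic $[u,v]$ has a vertex within distance $(u\cdot v)_z+3\delta$ of $z$. If $r\leq(u\cdot v)_z$, then the vertices of $[z,u]$ and $[z,v]$ at distance $r$ from $z$ are $4\delta$-close. Finally, there are $\alpha,c_0>0$ and a metric $d_\alpha$ on $G$ with
\begin{equation}\label{eq:visual}
c_0\,e^{-\alpha(u\cdot v)}\leq d_\alpha(u,v)\leq e^{-\alpha(u\cdot v)}\quad\text{for }u\neq v .
\end{equation}
We write $B(z,k):=\{v:d(z,v)\leq k\}$ and $O(z,k):=\{v:d(z,v)\geq k\}$.

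Given a geodesic $z_0,\dots,z_\ell$, we refer to $\pi(v):=(v\cdot z_\ell)_{z_0}$ as the \emph{height} of $v$. This function is $1$-Lipschitz and satisfies $\pi(z_t)=t$.

\begin{lemma}\label{lem:height}
For all $v$ and $t$, we have $(v\cdot z_0)_{z_t}-(v\cdot z_\ell)_{z_t}=t-\pi(v)$, and the smaller of these two products is at most $\delta$. If $\pi(u)\leq t\leq\pi(v)$ and one of the two heights differs from $t$ by more than $2\delta$, then $(u\cdot v)_{z_t}\leq2\delta$.
\end{lemma}

\begin{proof}
The identity follows by expanding the products, and the second claim from \eqref{eq:hyp} and $(z_0\cdot z_\ell)_{z_t}=0$. For the third, assume by symmetry that $\pi(v)>t+2\delta$. Then $(u\cdot z_\ell)_{z_t}\leq\delta$ and $(v\cdot z_\ell)_{z_t}>2\delta$, and \eqref{eq:hyp} gives the assertion.
\end{proof}

For $A\subset G$, let $\tau_A$ be the two-point function of the model on the subgraph induced by $A$. It increases with $A$ and $p$, and it is the supremum of $\tau_\Lambda$ over finite $\Lambda\subset A$. In particular, $\tau$ is left-continuous in $p$. By the inequalities of Harris and Griffiths, respectively,
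\begin{equation}\label{eq:harnack}
\tau(x,y)\geq\tau(x,z)\,\tau(z,y)\geq p^{d(x,z)}\,\tau(z,y).
\end{equation}
As $G$ has exponential growth, this also shows that $p_2<1$. In the Ising model, we write $\sigma_X:=\prod_{x\in X}\sigma_x$ and $\tau(X):=\av{\sigma_X}$. In both models, $\tau(\{x,y\}):=\tau(x,y)$ and $\tau(\emptyset):=1$. All upper bounds will come from the following classical substitute for the Markov property.

\begin{lemma}\label{lem:chain}
There is $C_0=C_0(\Delta)\geq1$ with the following property. Let $\Lambda\subset G$ be finite, $y\in\Lambda$ and $X\subset\Lambda\setminus\{y\}$, where $|X|=1$ for percolation and $|X|$ is odd for the Ising model. Then there is a measure of total mass $\tau_\Lambda(X\cup\{y\})$ on the paths in $\Lambda$ from $y$ to $X$ such that, for all $u_0=y,u_1,\dots,u_m=x\in X$ and $A_1,\dots,A_m\subset G$, the concatenations of paths from $u_{i-1}$ to $u_i$ in $A_i$ have mass at most
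\[ C_0^m\;\tau(X\setminus\{x\})\prod_{i=1}^m\tau_{A_i}(u_{i-1},u_i). \]
\end{lemma}

For percolation, select a self-avoiding open path by a fixed rule and apply the BK inequality (\cite[Section 2.3]{Gr}). For the Ising model, the path is the backbone of a random current, and the proof is recalled in Section \ref{sec:appendix}.

\section{Detours}

\begin{defn}
A detour of scale $k$ around $z$ is a path in $O(z,k)$ whose endpoints $u,v$ lie in $B(z,2k)$ and satisfy $(u\cdot v)_z\leq\sqrt k$. We set
\[ \eps(k):=\sum_{(u,v)}\tau_{O(o,k)}(u,v),\qquad\bar\eps(k):=\sum_{j\geq k}p^{-4j}\eps(j), \]
where $(u,v)$ runs over the possible pairs of endpoints for $z=o$.
\end{defn}

The endpoints of a detour can be moved to $z$ by \eqref{eq:harnack} at a cost which is only exponential in the scale. The next lemma shows that every path around a large ball contains a detour. Set $k_0:=25\delta^2$.

\begin{lemma}\label{lem:detour}
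Let $k\geq k_0$. If a path in $O(z,k)$ contains no detour around $z$ of scale at least $k$, then any two of its vertices satisfy $(u\cdot v)_z\geq\sqrt k-2\delta>2\delta$.
\end{lemma}

\begin{proof}
After increasing $k$, we may assume that the path has a vertex $w_0$ with $d(z,w_0)=k$. Let $w$ be any of its vertices. For $i\geq1$, let $w_i$ be the last vertex in $B(z,2^ik)$ on the subpath from $w_0$ to $w$, and stop as soon as the end of this subpath is reached. The piece from $w_i$ to $w_{i+1}$ lies in $O(z,2^ik)$ and has its endpoints in $B(z,2^{i+1}k)$. Since it is not a detour, $(w_i\cdot w_{i+1})_z>\sqrt{2^ik}$. As $(\sqrt2-1)\sqrt k\geq\delta$, it follows from \eqref{eq:hyp} by downward induction that $(w_i\cdot w)_z\geq\sqrt{2^ik}-\delta$. Hence $(w_0\cdot w)_z\geq\sqrt k-\delta$ for all $w$, and a last application of \eqref{eq:hyp} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:spheres}
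The sums $\sum_{|x|=n}\tau(o,x)^s$ are bounded in $n$ if $s=1$ and $p\leq p_c$, and if $s=2$ and $p\leq p_2$.
\end{lemma}

\begin{proof}
We follow \cite[Lemma 2.5]{Go}. By \cite[Lemma 2.4]{Go}, there is $r$ such that for all $x,y$ there is $g\in B(o,r)$ with $|xgy|\geq|x|+|y|$. Then $x$ is at bounded distance from $[o,xgy]$, so that $(x,y)\mapsto xgy$ has bounded multiplicity if $|x|$ and $|y|$ are fixed. Denote the sums by $S_n$. By \eqref{eq:harnack}, we have $\tau(o,xgy)\geq p^r\tau(o,x)\tau(o,y)$ and $S_{n+1}\leq\Delta p^{-2}S_n$. Hence $S_mS_n\leq CS_{m+n}$, where $C$ is uniform for $p$ bounded away from $0$. If $\sum_nS_n<\infty$, this forces $S_n\leq C$ for all $n$. The endpoint follows by left-continuity.
\end{proof}

\begin{proposition}\label{prop:superexp}
In both models, each $p\leq p_2$ is admissible. If $p$ is admissible, then $\eps(k)$ decays faster than any exponential. In particular, $\bar\eps(k)$ is finite and tends to $0$.
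\end{proposition}

\begin{proof}
Let $u,v$ be the endpoints of a detour of large scale $k$ around $o$. There are only exponentially many such pairs, so it suffices to bound $\tau_{O(o,k)}(u,v)$.

\step{Step 1. Random barriers.} Assume that $p\leq p_2$. We adapt \cite[Lemma 2.6]{Go}. Set $N:=k^2$ and $\vartheta:=d_\alpha(u,v)/(2N+1)$, and note that $\vartheta\geq c_0e^{-\alpha\sqrt k}/(3k^2)$. For $1\leq i\leq N$, choose $s_i$ independently and uniformly in $[(2i-1)\vartheta,2i\vartheta]$, and define
\[ A_i:=\{w\in O(o,k):|d_\alpha(u,w)-s_i|\leq e^{-\alpha(|w|-1)}\},\qquad A_0:=\{u\},\quad A_{N+1}:=\{v\}. \]
On a path from $u$ to $v$ in $O(o,k)$, the first vertex $w$ with $d_\alpha(u,w)\geq s_i$ belongs to $A_i$ by \eqref{eq:visual}. So the path visits the $A_i$ in order. Lemma \ref{lem:chain}, applied to finite subsets of $O(o,k)$, and the Cauchy-Schwarz inequality give
\[ \tau_{O(o,k)}(u,v)\leq C_0^{N+1}\prod_{i=0}^NQ_i^{1/2},\qquad Q_i:=\sum_{w\in A_i,\,w'\in A_{i+1}}\tau(w,w')^2 . \]
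If $w\in A_i$ and $w'\in A_{i+1}$, then $d_\alpha(w,w')\geq\vartheta/2$ for large $k$. Hence $(w\cdot w')\leq2\sqrt k$ and $d(w,w')\geq k$. For a given pair, this event has probability at most $C\vartheta^{-2}e^{-\alpha d(w,w')/3}$; for $i=0$ and $i=N$ we use here that $|u|,|v|\leq2k$. Moreover, if $g=w^{-1}w'$ is given, then $w^{-1}$ lies within $2\sqrt k+3\delta$ of a fixed geodesic $[o,g]$, which leaves at most $(|g|+1)e^{C\sqrt k}$ pairs. Therefore, the expectation of $\sum_iQ_i$ is at most
\[ e^{C'\sqrt k}\sum_{n\geq k}(n+1)e^{-\alpha n/3}\sum_{|g|=n}\tau(o,g)^2, \]
which tends to $0$ by Lemma \ref{lem:spheres}. So for large $k$, the $s_i$ can be chosen with $Q_i\leq(2C_0)^{-2}$ for all $i$, and $\tau_{O(o,k)}(u,v)\leq2^{-k^2}$. For percolation, Lemma \ref{lem:detour} now gives $q(k)\leq\sum_{j\geq k}\eps(j)\to0$, so that $p$ is admissible.

\step{Step 2. Renormalisation.} Now consider percolation and assume only that $q(k)\to0$. Take a self-avoiding open path in $O(o,k)$ whose endpoints have Gromov product $0$. For large $k$, its steps have $d_\alpha$-length at most $c_0/3$. So it can be cut into two pieces, each with endpoints at $d_\alpha$-distance at least $c_0/3$. By \eqref{eq:visual}, there is a constant $m$ such that a geodesic between the endpoints of either piece has a vertex $z\in B(o,m)$. This piece lies in $O(z,k-m)$. The BK inequality yields
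\[ q(k)\leq\big(|B(o,m)|\,q(k-m)\big)^2 . \]
As $q$ decreases to $0$, iteration shows that $q(k)\leq\exp(-c\,2^{k/m})$ for some $c>0$ and all large $k$. Finally, $[u,v]$ meets $B(o,\sqrt k+3\delta)$, so that $\tau_{O(o,k)}(u,v)\leq q(\lfloor k/2\rfloor)$ for large $k$.
\end{proof}

\begin{remark}\label{rem:uniform}
The constants in the proof of Theorem \ref{thm:A} and in Propositions \ref{prop:ising} and \ref{prop:perc} depend only on the graph, on an upper bound for $\eps(\cdot)$ and on lower bounds for $p$ and $1-p$. As $\eps(k)$ increases with $p$, they are uniform on compact sets of admissible parameters.
\end{remark}

\section{Ancona-Gouëzel-Lalley inequalities for interacting models}\label{sec:AGL}

From now on, $p$ is admissible.

\begin{proof}[Proof of Theorem \ref{thm:A} (i)]
The lower bound is \eqref{eq:harnack}. For the upper bound, we may assume by \eqref{eq:harnack} that $x\neq y$ and $z\in[x,y]$. By Lemma \ref{lem:detour}, a path between $x$ and $y$ meets $B(z,k_0)$ or contains a detour around $z$ of scale at least $k_0$. Cut the path at a vertex of this ball or at the endpoints of the detour. Lemma \ref{lem:chain} and \eqref{eq:harnack} then give
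\[ \tau_\Lambda(x,y)\leq\Big(C_0^2\,|B(o,k_0)|\,p^{-2k_0}+C_0^3\,\bar\eps(k_0)\Big)\,\tau(x,z)\,\tau(z,y) \]
for all finite $\Lambda$ containing $x$ and $y$.
\end{proof}

The following setup is used for part (ii) in both models. Fix a geodesic $z_0,\dots,z_\ell$ with height $\pi$, and integers $0\leq a<b\leq\ell$. Set $L:=5\delta$, let $K\geq k_0+L$ be a large integer to be chosen independently of the geodesic, and set $M:=2K+3$. We refer to the integers
\[ t=a+iM,\qquad1\leq i\leq N:=\lfloor(b-a)/M\rfloor-1, \]
as \emph{sites}, and put $B_t:=B(z_t,K)$. The estimates below are trivial for bounded $b-a$, so we assume that $N\geq1$.

\begin{proposition}\label{prop:ising}
For the Ising model, there are $C>0$ and $\lambda\in(0,1)$ such that, for all sets $X,X'\subset\{\pi\leq a\}$ of odd cardinality and all $y,y'\in\{\pi\geq b\}$, the products $P:=\av{\sigma_X\sigma_y}\av{\sigma_{X'}\sigma_{y'}}$ and $P':=\av{\sigma_X\sigma_{y'}}\av{\sigma_{X'}\sigma_y}$ satisfy
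\[ |P-P'|\leq C\,(|X|+|X'|)\,\lambda^{b-a}\,(P+P'). \]
\end{proposition}

\begin{proof}
Assume that $y\neq y'$, and let $\Lambda$ be a finite set containing $X,X',y,y'$ and all $B_t$.

\step{Step 1. The backbone meets most balls.} Consider a path from $y$ to $x\in X$. For each site $t$, take its piece between the first visits to $\{\pi\leq t+3\delta+1\}$ and to $\{\pi\leq t\}$. These pieces are traversed one after the other. If the path misses $B_t$, then by Lemmas \ref{lem:height} and \ref{lem:detour} the piece contains a detour around $z_t$ of scale at least $K$. By Lemma \ref{lem:chain} and \eqref{eq:harnack}, the paths which miss the balls at given sites $t_1<\dots<t_m$ therefore have mass at most
\[ C_0^{2m+1}\bar\eps(K)^m\sum_{x\in X}\tau(y,z_{t_m})\,\tau(z_{t_m},z_{t_{m-1}})\cdots\tau(z_{t_1},x)\,\tau(X\setminus\{x\}). \]
Each summand is at most $\av{\sigma_X\sigma_y}$ by Griffiths' inequality. Choose $K$ with $C_0^2\bar\eps(K)\leq2^{-8}$, and sum over the at most $2^N$ sets of $\lceil N/4\rceil$ sites. It follows that the paths which miss at least $N/4$ balls have mass at most $C_0|X|2^{-N}\av{\sigma_X\sigma_y}$.

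\step{Step 2. Switching.} A current $\mathbf n$ assigns a non-negative integer to each edge of $\Lambda$, and its sources are the vertices where the sum of these integers is odd. Give $\mathbf n$ the weight $\prod_e\beta^{\mathbf n_e}/\mathbf n_e!$, divided by the total weight of the sourceless currents. Then the currents with sources $X\cup\{y\}$ have mass $\tau_\Lambda(X\cup\{y\})$, and the path of Lemma \ref{lem:chain} is a function of the set of odd edges which uses only such edges (see Section \ref{sec:appendix}). Given the parities, the even edges are independently non-zero with probability $1-1/\cosh\beta$.

Consider pairs $(\mathbf n,\mathbf n')$ with sources $X\cup\{y\}$ and $X'\cup\{y'\}$, and let $J$ be the event that $y$ and $y'$ are joined in the support of $\mathbf n+\mathbf n'$. If both backbones meet $B_t$ and $\mathbf n$ is non-zero on all edges within $B_t$, then $J$ occurs. Given the parities, the latter condition holds independently for each $t$ with probability at least some $\kappa=\kappa(K,p)>0$. If each backbone misses fewer than $N/4$ balls, then at least $N/2$ balls are met by both. By Step 1, the complement of $J$ thus has mass at most
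\[ \big(C_0(|X|+|X'|)2^{-N}+(1-\kappa)^{N/2}\big)\,P . \]
The same bound with $P'$ holds for the sources $X\cup\{y'\}$ and $X'\cup\{y\}$. The switching lemma (\cite{GHS,Ai}) states that $J$ has the same mass for these two choices of sources. Letting $\Lambda\uparrow G$ proves the proposition.
\end{proof}

For percolation, we treat vertices and ends at the same time. Recall that an end of $\omega$ is a family $(\cC_F)$, indexed by the finite sets $F\subset E$ and decreasing in $F$, where $\cC_F$ is the vertex set of an infinite cluster of $\omega\setminus F$. A path to the end is a self-avoiding open ray which eventually stays in each $\cC_F$. The $\sigma$-algebra of $\Omega^*$ is generated by $\omega$ and the events $\{v\in\cC_F\}$.

A \emph{target} is a pair $(\nu,y)$ of one of two kinds. Either $\nu=\PP_p$, $y$ is a vertex and $\cC_F$ denotes the cluster of $y$ in $\omega\setminus F$, or $\nu$ is conformal and $y=\e$. The target \emph{lies in} $V\subset G$ if $y\in V$ or, respectively, if almost everywhere $\cC_F\subset V$ for some $F$. We write $h(v):=\nu(v\con y)$. A \emph{local event based at $x$} is the intersection of $\{x\in\cC_\emptyset\}=\{x\con y\}$ with a finite Boolean combination of events $\{e\in\omega\}$ and $\{v\in\cC_F\}$. It makes sense for each target, and it \emph{lives in} $V$ if all vertices and edges in its definition do.

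Conformality has the following consequence. If an event of finite measure is invariant under changing the state of any single edge of a set $E'$, then on this event the edges of $E'$ are independently open with probability $p$. In particular, we may condition on $y$ and on the states outside a finite set of edges, and apply the Harris and BK inequalities inside this set. Exhausting $E$ gives
\begin{equation}\label{eq:target}
h(u)\geq\tau(u,v)\,h(v),\qquad\nu\big(\{u\con v\text{ in }A\}\circ\{v\con y\}\big)\leq\tau_A(u,v)\,h(v),
\end{equation}
where $\circ$ denotes disjoint occurrence.

\begin{lemma}\label{lem:crossing}
There is $C_1>0$ such that, for integers $0\leq s<s'\leq\ell$ with $s'-s\geq3\delta$, each $x\in\{\pi\leq s\}$ and each target in $\{\pi\geq s'\}$,
\begin{gather*}
\nu(\{\pi\leq s\}\con y)\leq C_1h(z_s),\qquad\PP_p(x\con\{\pi\geq s'\})\leq C_1\tau(x,z_{s'}),\\
\PP_p(\{\pi\leq s\}\con\{\pi\geq s'\})\leq C_1^2\,\tau(z_s,z_{s'}).
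\end{gather*}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:height} and \ref{lem:detour}, a self-avoiding open path from $\{\pi\leq s\}$ to $y$ meets $B(z_s,k_0)$, or contains a detour around $z_s$ of scale at least $k_0$ followed by a disjoint path to $y$. So \eqref{eq:target} gives the first bound with $C_1=|B(o,k_0)|p^{-k_0}+\bar\eps(k_0)$. The second is the first for the reversed geodesic. The argument remains valid if $y$ is a set of vertices. Applying it to $y=\{\pi\geq s'\}$, and then the second bound to $x=z_s$, gives the third.
\end{proof}

For a site $t$, let $E_t^+$ be the set of edges with both endpoints in $\{\pi\geq t\}$, let $E_t^-:=E\setminus E_t^+$, and put $W_t:=\{t\leq\pi<t+1\}\setminus\{z_t\}$. We call $t$ \emph{clean} if
\begin{itemize}
\item[$(-)$] no open path in $E_t^-$ joins $\{\pi\leq t-2L\}$ to $W_t$, and
\item[$(+)$] no open path in $E_t^+$ joins $\{\pi\geq t+2L\}$ to $W_t$.
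\end{itemize}
Suppose that $t$ is clean and that the target lies in $\{\pi\geq b\}$. On an open path from $\{\pi\leq a\}$ to $y$, the first vertex with $\pi\geq t$ and the last vertex with $\pi<t+1$ are then both equal to $z_t$. So if $v$ and $F$ live in $\{\pi\leq a\}$, then
\begin{equation}\label{eq:cut}
v\in\cC_F\quad\Longleftrightarrow\quad v\con z_t\text{ in }E_t^-\setminus F\ \text{ and }\ z_t\con y\text{ in }E_t^+ .
\end{equation}

\begin{proposition}\label{prop:perc}
For percolation, there are $C>0$ and $\lambda\in(0,1)$ with the following property. Let $(\nu,y)$ and $(\nu',y')$ be targets in $\{\pi\geq b\}$, and let $U,U'$ be local events which live in $\{\pi\leq a\}$ and are based at $x$ and $x'$. Then
\begin{gather}
\nu(x\con y,\text{ no site is clean})\leq C\lambda^{b-a}h(x),\label{eq:noclean}\\
|\nu(U)\nu'(U')-\nu'(U)\nu(U')|\leq C\lambda^{b-a}\big(h(x)h'(x')+h'(x)h(x')\big).\label{eq:swap}
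\end{gather}
\end{proposition}

\begin{proof}
Call a site $t$ \emph{blocked} if no open path which avoids $B_t$ joins $\{|\pi-t|\leq L\}$ to $\{|\pi-t|\geq2L\}$. We show that most sites are blocked (Step 1), that a blocked site can be made clean (Step 2), and that two configurations therefore have a common clean site (Step 3), at which the targets can be exchanged (Step 4).

Let $F_t$ be the set of edges with an endpoint in $B_t$. Being blocked and being clean depend only on the edges within the slab $\{|\pi-t|\leq2L+1\}$, and being blocked does not depend on $F_t$. Moreover, $F_t$ does not meet the slab of any other site.

\step{Step 1. Most sites are blocked.} If $t$ is not blocked, then by Lemmas \ref{lem:height} and \ref{lem:detour} there is an open detour of scale at least $K-L$ around $z_{t-L}$ or $z_{t+L}$. This has probability at most $2\bar\eps(K-L)$.

Let $t_1<\dots<t_m$ be sites and $R:=2L+2$. Removing their slabs divides the range of $\pi$, and hence the rest of $G$, into $m+1$ gaps. If $x\con y$, then the first gap contains an open path from $x$ to $\{\pi\geq t_1-R\}$, the intermediate gaps contain open paths from $\{\pi\leq t_i+R\}$ to $\{\pi\geq t_{i+1}-R\}$, and the last gap contains an open path from $\{\pi\leq t_m+R\}$ to $y$. These events and the $m$ events in the slabs involve disjoint sets of edges. Hence, by Lemma \ref{lem:crossing}, \eqref{eq:harnack} and \eqref{eq:target},
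\begin{align*}
\nu(x\con y,\text{ no }t_i\text{ is blocked})&\leq C_2^{m+1}\big(2\bar\eps(K-L)\big)^m\,\tau(x,z_{t_1})\,\tau(z_{t_1},z_{t_2})\cdots h(z_{t_m})\\
&\leq C_2\big(2C_2\,\bar\eps(K-L)\big)^m\,h(x),
\end{align*}
where $C_2\geq1$ does not depend on $K$. Fix $K$ with $2C_2\bar\eps(K-L)\leq2^{-8}$. Then
\begin{equation}\label{eq:blocked}
\nu(x\con y,\text{ at least }N/4\text{ sites are not blocked})\leq C_22^{-N}h(x).
\end{equation}

\step{Step 2. Local modification.} Assume that $x\con y$ and that $t$ is blocked. We claim that the states in $F_t$ can be changed so that $t$ is clean and still $x\con y$.

An open path from $x$ to $y$ has to meet $B_t$. Let $u$ be its vertex before the first visit, and $v$ its vertex after the last visit. As $t$ is blocked, $\pi(u)<t-L$ and $\pi(v)>t+L$. By Lemma \ref{lem:height}, $(u\cdot z_0)_{z_t}>L$. Define the \emph{left path} as follows. Go along $[u,z_t]$ to the vertex at distance $L$ from $z_t$, then in at most $4\delta$ steps to $z_{t-L}$, and then along the fixed geodesic to $z_t$. A vertex $w$ of the first part has $(w\cdot z_0)_{z_t}\geq L-\delta$ by \eqref{eq:hyp}, so that $\pi(w)\leq t-3\delta$ by Lemma \ref{lem:height}. On the second part, $\pi\leq t-\delta$. So the left path lies in $B_t$ except for $u$, and in $\{\pi<t\}$ except for $z_t$. In the same way, there is a \emph{right path} from $z_t$ to $v$ which lies in $B_t$ except for $v$, and in $\{\pi\geq t+1\}$ except for $z_t$.

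Open these two paths and close all other edges of $F_t$. Then $x\con y$. A cluster in $E_t^-$ of the new configuration which meets $\{\pi\leq t-2L\}$ is a single vertex of $B_t$, or a cluster of $\omega$ outside $B_t$, or the union of the left path with the cluster of $x$ outside $B_t$. Since $t$ is blocked, none of these meets $W_t$. This proves $(-)$, and $(+)$ follows in the same way.

\step{Step 3. A common clean site.} Consider the finite measure $\nu\otimes\nu'$ on $\{x\con y\}\times\{x'\con y'\}$. Condition on the set $T$ of sites which are blocked in both configurations; this set does not depend on the states in any $F_t$. Let $t\in T$, and condition further on everything except the states of $F_t$ in the two configurations. This determines which of the other sites are clean. By Step 2, $t$ is then clean in both configurations with conditional probability at least $\kappa:=\min\{p,1-p\}^{2|F_t|}$. Treating the sites of $T$ one at a time, we see that, given $T$, there is no common clean site with probability at most $(1-\kappa)^{|T|}$. Together with \eqref{eq:blocked}, this gives
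\begin{equation}\label{eq:common}
\nu\otimes\nu'(x\con y,\ x'\con y',\text{ no common clean site})\leq\big(2C_22^{-N}+(1-\kappa)^{N/2}\big)h(x)h'(x').
\end{equation}
The case $x'=x$ and $(\nu',y')=(\nu,y)$ implies \eqref{eq:noclean}.

\step{Step 4. Exchange of the targets.} Let $R_t$ be the event that $(+)$ holds and that $z_t\con y$ in $E_t^+$. It has finite measure and does not involve the edges of $E_t^-$. The slabs of the sites before $t$ involve only edges of $E_t^-$. So by \eqref{eq:cut}, the part of $U\times U'$ on which $t$ is the first common clean site is of the form $Z_t\cap(R_t\times R_t)$, where $Z_t$ depends only on the states of $E_t^-$ in the two configurations and is the same event for all targets. Its measure is
\[ (\PP_p\otimes\PP_p)(Z_t)\;\nu(R_t)\,\nu'(R_t), \]
which is symmetric in the two targets. Summing over $t$ and applying \eqref{eq:common} to both orders of the targets proves \eqref{eq:swap}.
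\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} (ii)]
Use a geodesic from $x$ to $y$. Then $n=\pi(y')-\pi(x')$, and $a:=\lceil\pi(x')\rceil$ and $b:=\lfloor\pi(y')\rfloor$ satisfy $b-a\geq n-1$. Apply Proposition \ref{prop:ising} with $X=\{x\}$ and $X'=\{x'\}$, or \eqref{eq:swap} with $U=\{x\in\cC_\emptyset\}$ and $U'=\{x'\in\cC_\emptyset\}$. Either shows that the numerator $P$ and the denominator $P'$ satisfy $|P-P'|\leq C\lambda^n(P+P')$. For large $n$, this is the assertion. Uniformity follows from Remark \ref{rem:uniform}.
\end{proof}

\begin{proposition}\label{prop:decay}
In both models, $\tau(o,x)$ decays exponentially in $|x|$ for each admissible $p$. Moreover, $p_c<p_2$.
\end{proposition}

\begin{proof}
For percolation, use a geodesic $[o,x]$ with $a=0$ and $b=|x|$. Independently for each site $t$, with probability at least $\frac12(1-p)^{|F_t|}$, the site is blocked and $F_t$ is closed. This separates $o$ from $x$, so $\tau$ decays exponentially. The inequality $p_c<p_2$ follows from Hutchcroft's theorem (\cite[Theorem 2.1]{Hu}) that the matrix $\tau$ is bounded on $\ell^2(G)$ for some $p>p_c$.

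For the Ising model, $C\tau$ is submultiplicative along geodesics by Theorem \ref{thm:A} (i). So it suffices to prove that $\tau(o,x)\to0$. If not, then the same inequality and $\tau\leq1$ yield a geodesic ray $\gamma$ from $o$ with $\inf_s\tau(o,\gamma(s))>0$. As $G$ is non-elementary, there are $g_1,g_2,g_3$ such that the rays $g_i\gamma$ have distinct endpoints. Let $D$ bound the Gromov products of points on two different ones of these rays. Given $0\leq r,s\leq n$, it follows from \eqref{eq:hyp} that for at least one $i$, the point $w:=\gamma(s)g_i\gamma(r)$ satisfies
\[ (w\cdot o)_{\gamma(s)}\leq D+\delta\quad\text{and}\quad(w\cdot\gamma(n))_{\gamma(s)}\leq D+\delta . \]
By Lemma \ref{lem:height}, $w$ determines $s$ up to a bounded error, and hence also $r$. We thus obtain at least $cn^2$ points $w$ with $|w|\leq2n+C$, and $\tau(o,w)\geq c$ for each of them by \eqref{eq:harnack}. This contradicts Lemma \ref{lem:spheres}.

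At $p_c$, exponential decay and Lemma \ref{lem:spheres} with $s=1$ show that $\sum_{|x|=n}\tau(o,x)^2$ decays exponentially. On a hyperbolic group, convolution by a function $f$ supported in $B(o,n)$ has norm at most $C(1+n)^C\|f\|_2$ on $\ell^2(G)$ (\cite{dlH,Jo}). So the matrix $\tau$ is bounded at $p_c$. For finite $\Lambda$, Lebowitz' inequality (\cite{Le}) gives
\[ 0\leq\partial_\beta\tau_\Lambda(x,y)\leq\sum_{d(u,v)=1}\tau_\Lambda(x,u)\,\tau_\Lambda(v,y). \]
Hence the operator norm of $\tau_\Lambda$ grows at rate at most $\Delta\|\tau_\Lambda\|^2$, and remains bounded, uniformly in $\Lambda$, slightly beyond $p_c$. In particular, $p_c<p_2$.
\end{proof}

\section{Geometry of the Martin boundary}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For the points $o,x,y,y'$, the number $n$ in Theorem \ref{thm:A} (ii) is at least $(y\cdot y')-|x|$. After increasing $n_0$, we obtain
\begin{equation}\label{eq:holder}
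|\log\K(x,y)-\log\K(x,y')|\leq C\lambda^{(y\cdot y')-|x|}\quad\text{if }(y\cdot y')\geq|x|+n_0 .
\end{equation}
So $\K(x,\cdot)$ extends continuously to the compact space $G\cup\partial G$, and $\partial G\to\mathcal{M}_p$ is well defined and onto. Let $\xi\neq\zeta$ and $n:=\lfloor(\xi\cdot\zeta)\rfloor$. In the series which defines the metric, use \eqref{eq:holder} for $|x|\leq n/2$, and the bound $|\log\K(x,\cdot)|\leq|x|\log(1/p)$ for the other terms. This shows that the images of $\xi$ and $\zeta$ have distance at most $C(\lambda^{n/2}+n2^{-n/2})$.

For the converse, let $z$ and $x$ be the points at distance $n$ and $n+r$ from $o$ on a ray to $\xi$. The products $(o\cdot\xi)_x$, $(o\cdot\zeta)_z$ and $(x\cdot\zeta)_z$ are bounded in terms of $\delta$. So Theorem \ref{thm:A} (i) gives
\[ \K(x,\xi)\asymp\frac1{\tau(o,z)\,\tau(z,x)},\qquad\K(x,\zeta)\asymp\frac{\tau(z,x)}{\tau(o,z)} . \]
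By Proposition \ref{prop:decay}, there is a fixed $r$ for which the quotient exceeds $e$. The distance of the images is then at least $(2\Delta)^{-n-r}$. As the visual distance of $\xi$ and $\zeta$ is comparable to $e^{-\alpha n}$, the theorem follows.
\end{proof}

\begin{remark}
If $g\in G$ has infinite order, then $\tau(o,g^{n+1})/\tau(o,g^n)=\K(g^{-1},g^n)$ converges exponentially fast by \eqref{eq:holder}. Hence $\tau(o,g^n)\sim c\,\K(g^{-1},g^\infty)^n$ with $c>0$. In contrast to $\mathbb{Z}^d$ for $d\geq2$, there is no polynomial correction.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We show that the distinguished end converges (Step 1), construct a conformal measure over each $\xi$ (Steps 2 and 3), and compare it with an arbitrary conformal measure (Step 4). For given $\xi$, Proposition \ref{prop:perc} is always applied to an initial segment of a ray from $o$ to $\xi$, with $b=\ell-\delta$. Then $\pi(v)\leq|v|$, and by \eqref{eq:hyp} all vertices in some neighbourhood of $\xi$ in $G\cup\partial G$ have height at least $b$.

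\step{Step 1. Convergence of the end.} Let $\nu$ be conformal. By \eqref{eq:target}, the event that some path to $\e$ contains a detour of scale $j$ around $o$ has measure at most $p^{-2j}\eps(j)h(o)$. So almost everywhere this happens for only finitely many $j$. Let $k\geq k_0$ exceed all of them, and let $F$ consist of the edges which meet $B(o,k)$. Any two vertices $u,v\in\cC_F$ are the starting points of paths to $\e$ which stay in $\cC_F$ and have a common vertex. By Lemma \ref{lem:detour} and \eqref{eq:hyp}, $(u\cdot v)\geq\sqrt k-3\delta$. So the sets $\cC_F$ shrink to a point $\Phi(\omega,\e)\in\partial G$. The map $\Phi$ is measurable and invariant under changes of finitely many edges. Hence the restriction of $\nu$ to $\{\Phi\in V\}$ is conformal for each Borel set $V$.

\step{Step 2. Accumulation points.} For a vertex $y$, regard $(\omega,(\cC_F))$ as an element of the compact space $\{0,1\}^E\times\prod_F\{0,1\}^G$, and let $\mu_y$ be its law divided by $\tau(o,y)$. Local events are open and closed in this space, and $\mu_y(x\in\cC_\emptyset)=\K(x,y)\leq p^{-|x|}$. So each sequence $y\to\xi$ has a subsequence along which $\mu_y$ converges on all local events to a measure $\nu_\xi$ on $\{\cC_\emptyset\neq\emptyset\}$, and $\nu_\xi(o\in\cC_\emptyset)=1$.

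The following properties pass to the limit. The set $\cC_F$ decreases in $F$ and is a union of clusters of $\omega\setminus F$. These clusters are infinite, because $|y|\to\infty$. If $x\in\cC_\emptyset$, then $\cC_F$ contains $x$ or an endpoint of an edge of $F$, and so it is not empty.

To see that $\nu_\xi$ is a measure on $\Omega^*$, it remains to show that $\cC_F$ is a single cluster. Let $U_r$ be the local event that $v,v'\in\cC_F$, but that $v$ and $v'$ are not joined in $\omega\setminus F$ within $B(o,r)$. Choose $a$ such that $v$, $v'$ and $F$ live in $B(o,a)$, and fix $b>a$. By \eqref{eq:cut} and \eqref{eq:noclean}, for $y$ close to $\xi$,
\[ \mu_y(U_r)\leq C\lambda^{b-a}p^{-|v|}+\sum_tp^{-t}\;\PP_p\big(v\con v'\text{ in }E_t^-\setminus F,\text{ but not within }B(o,r)\big). \]
Letting $y\to\xi$, then $r\to\infty$ and then $b\to\infty$ shows that $\nu_\xi(\bigcap_rU_r)=0$.

\step{Step 3. Conformality and direction.} Under $\mu_y$, the state of an edge $e$ is independent of the other states and of the sets $\cC_F$ with $e\in F$. This passes to the limit. These data determine $(\omega,\e)$ up to the state of $e$, so $\nu_\xi$ is conformal.

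Let $a\geq|x|$, and let $F$ contain the edges at $z_t$ for all sites $t$. If some site is clean, then $\cC_F$ does not meet $\{\pi\leq a\}$. The event that $x\in\cC_\emptyset$ and that $\cC_F$ meets $\{\pi\leq a\}$ is open, so by \eqref{eq:noclean} its $\nu_\xi$-measure is at most $C\lambda^{b-a}p^{-|x|}$. By \eqref{eq:hyp}, a vertex $v$ with $\pi(v)>a$ has $(v\cdot\xi)\geq a-\delta$. Letting $b\to\infty$ and then $a\to\infty$, we conclude that $\Phi=\xi$ almost everywhere for $\nu_\xi$.

\step{Step 4. Uniqueness and integral representation.} Fix a local event $U$ and $\epsilon>0$. Apply \eqref{eq:swap} with $\nu'=\nu_\xi$, $U'=\{o\in\cC_\emptyset\}$, $a$ fixed and $b$ large. It follows that $\xi$ has a neighbourhood $V$ in $\partial G$ such that each conformal $\nu$ which is carried by $\{\Phi\in V\}$ satisfies
\begin{equation}\label{eq:compare}
|\nu(U)-\nu(o\con\e)\,\nu_\xi(U)|\leq\epsilon\,\nu(o\con\e).
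\end{equation}
Local events determine conformal measures. So each conformal measure carried by $\{\Phi=\xi\}$ is a multiple of $\nu_\xi$. Consequently, $\nu_\xi$ is minimal and does not depend on the subsequence, that is, $\mu_y\to\nu_\xi$. By \eqref{eq:compare}, $\xi\mapsto\nu_\xi(U)$ is continuous.

Now let $\nu$ be any conformal measure, and set $m(V):=\nu(o\con\e,\ \Phi\in V)$. Partition $\partial G$ into finitely many Borel sets, each contained in one of the above neighbourhoods. Applying \eqref{eq:compare} to the corresponding restrictions of $\nu$ and to the measures $\nu_\zeta$ gives
\[ \Big|\nu(U)-\int\nu_\zeta(U)\,dm(\zeta)\Big|\leq2\epsilon\,\nu(o\con\e). \]
Hence $\nu=\int\nu_\zeta\,dm(\zeta)$. By Step 3, any representing measure is equal to this $m$. If $\nu$ is minimal, then its restrictions to the sets $\{\Phi\in V\}$ are multiples of $\nu$, so that $m$ is a point mass.
\end{proof}

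\section{Applications to critical clusters, boundary correlations and tessellations}

\begin{proof}[Proof of Theorem \ref{thm:D}]
\textsc{Part (i).} We indicate the dependence on $p$ by an index. Set $f_p(y):=\PP_p(A\mid o\con y)$. By \eqref{eq:swap} for a geodesic $[o,y]$ and Remark \ref{rem:uniform}, $|f_p(y)-f_p(y')|\leq C_A\lambda^{(y\cdot y')}$ for all $p\in[p_c/2,p_c]$. After conditioning on the edges on which $A$ depends, $\PP_p(o\con y)$ is still left-continuous in $p$. So as $p\uparrow p_c$, the functions $f_p$ converge pointwise, and hence uniformly on $G\cup\partial G$, to $f_{p_c}$. The same holds for $\K_p(x,\cdot)$. By Theorem \ref{thm:B}, $f_{p_c}(\xi)=\nu_\xi(A,\,o\con\e)$.

We now use Patterson's construction. The quotient in the theorem is $\int f_p\,dm_p$, where $m_p$ is the probability measure on $G$ proportional to $\tau_p(o,\cdot)$, and $d(x_*m_p)=\K_p(x,\cdot)\,dm_p$. As $\sum_y\tau_p(o,y)\to\infty$ for $p\uparrow p_c$ (\cite{AN}), each accumulation point $m$ of $(m_p)$ is carried by $\partial G$ and satisfies $d(x_*m)=\K(x,\cdot)\,dm$.

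It remains to show that there is only one such probability measure, which is the usual shadow argument (cf. \cite{Co}). Put $\mathcal{S}(x):=\{\xi:(o\cdot\xi)_x\leq D\}$. The complement of $x^{-1}\mathcal{S}(x)$ has small diameter if $D$ is large, and $m$ is not a point mass since $G$ fixes no point of $\partial G$. So for large $D$, Theorem \ref{thm:A} (i) gives
\[ 1\asymp m(x^{-1}\mathcal{S}(x))=\int_{\mathcal{S}(x)}\K(x,\xi)\,dm(\xi)\asymp\frac{m(\mathcal{S}(x))}{\tau(o,x)} . \]
The sets $\mathcal{S}(x)$ with $|x|=n$ cover $\partial G$ with bounded multiplicity, and their diameters tend to $0$. Hence any two solutions $m,m'$ are equivalent, and $dm'/dm$ is $G$-invariant. If this density were not constant, then the normalised restriction of $m$ to $\{dm'/dm>1\}$ would be a solution which is not equivalent to $m$. So $m=m'$.

\step{Part (ii).} Denote the quotient by $W(y_1,\dots,y_{2k})$. On a neighbourhood of $(\xi_1,\dots,\xi_{2k})$, the products $(y_i\cdot y_j)$ with $i\neq j$ are bounded by an integer $a$. Apply Proposition \ref{prop:ising} to a geodesic $[o,y_1]$, with $X=\{y_2,\dots,y_{2k}\}$ and $X'=\{o\}$. It shows that replacing $y_1$ by $y_1'$ changes $\log W$ by at most $C\lambda^{(y_1\cdot y_1')}$, provided that $(y_1\cdot y_1')$ is large. The same holds for the other coordinates. So $\log W$ has a locally Hölder continuous limit. The transformation rule holds for vertices $y_i$, by the invariance of the correlations and because $\tau(o,gy)=\K(g^{-1},y)\tau(o,y)$, and it passes to the limit.
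\end{proof}

We close with a case in which admissibility is also necessary for the conclusion of Theorem \ref{thm:C}. Let $p_u$ be the infimum of the parameters for which there is a unique infinite cluster.

\begin{proposition}\label{prop:planar}
Assume that the Cayley graph is the graph of a regular tessellation of the hyperbolic plane by compact polygons, and consider percolation. Then $p$ is admissible if and only if $p<p_u$. The Martin boundary is a circle for $p<p_u$ and a point for $p\geq p_u$.
\end{proposition}

\begin{proof}
Let $p<p_u$. By \cite[Theorems 3.7 and 4.1, Lemma 4.3]{BS}, the duals of the closed edges almost surely contain rays which converge to a dense set of points of the circle. There is $\theta>0$ such that distant vertices $u,v$ with $(u\cdot v)=0$ are seen from $o$ at an angle of at least $\theta$. Choose finitely many of the dual rays whose limits cut the circle into arcs shorter than $\theta/4$. Open paths cannot cross these rays. So for large $k$, no open path in $O(o,k)$ joins such a pair $u,v$. Hence $q(k)\to0$, and Theorem \ref{thm:C} applies.

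For $p\geq p_u$, there is a unique infinite cluster (\cite[Theorems 1.2, 3.7 and 3.8]{BS}). As $\PP_p$ is mixing, $\tau(x,y)\to\PP_p(o\con\infty)^2>0$ as $|y|\to\infty$. So $\K(x,y)\to1$ for all $x$, and $p$ is not admissible by Proposition \ref{prop:decay}.
\end{proof}

\section{Appendix: The backbone of a current}\label{sec:appendix}

For completeness, we prove Lemma \ref{lem:chain} for the Ising model. The construction is due to Aizenman (\cite{Ai}, see also \cite{AF}). For a finite graph $H$, let $Z_H(Y)$ be the sum of $p^{|\eta|}$ over the edge sets $\eta$ whose set of vertices of odd degree is $Y$. Then $\tau_H(Y)=Z_H(Y)/Z_H(\emptyset)$, and $p^{|\eta|}/Z_H(\emptyset)$ is the mass of the currents whose set of odd edges is $\eta$.

Fix an order on $E$, and let $Y=X\cup\{y\}$. Starting from $y$, examine in order the unexamined edges at the current vertex until one belongs to $\eta$, cross this edge, and stop on reaching $X$. By parity, this defines a path from $y$ to $X$, the \emph{backbone} of $\eta$. The measure in Lemma \ref{lem:chain} is its distribution for the graph induced by $\Lambda$.

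Call a path $w$ \emph{legal} in $H$ if, under this rule, it never crosses an edge which was examined at an earlier step. Let $\bar w$ be the set of edges examined along $w$, and put
\[ \rho_H(w):=p^{|w|}\,Z_{H\setminus\bar w}(\emptyset)/Z_H(\emptyset)\leq1 . \]
Let $w$ be a legal path from $y$ which ends at its first visit to $X$, at $x$. It is the backbone of $\eta$ if and only if $\eta\cap\bar w$ consists of the edges of $w$. So its mass is
\[ \rho_H(w)\,\tau_{H\setminus\bar w}(X\setminus\{x\})\leq\rho_H(w)\,\tau(X\setminus\{x\}). \]
Moreover, $\rho_H(w_1w_2)=\rho_H(w_1)\rho_{H\setminus\bar w_1}(w_2)$, where $w_2$ is legal in $H\setminus\bar w_1$. By summing over the pieces from the last to the first, Lemma \ref{lem:chain} follows once we show that, for each finite subgraph $H$ of the Cayley graph,
\begin{equation}\label{eq:rho}
\sum_w\rho_H(w)\leq C_0\,\tau_A(u,v),
\end{equation}
where $w$ runs over the legal paths from $u$ to $v$ in $A$.

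If $e$ has endpoints $e^-,e^+$, then $Z_H(\emptyset)/Z_{H\setminus e}(\emptyset)=1+p\,\tau_{H\setminus e}(e^-,e^+)$. This is at least $1$, and it increases with $H$ by Griffiths' inequality. Removing the edges of $\bar w$ one at a time, we get $\rho_H(w)\leq\rho_{H'}(w)$, where $H'$ is the subgraph of $H$ induced by $A$, in which $w$ is still legal. By the case $X=\{v\}$ above, the legal paths in $H'$ from $u$ which end at their first visit to $v$ have total weight $\tau_{H'}(u,v)\leq\tau_A(u,v)$. Each later return to $v$ consists of one of at most $\Delta$ steps, followed by a path stopped at $v$, and so contributes a factor of at most $\Delta$. There are at most $\Delta$ returns. Hence \eqref{eq:rho} holds with $C_0=\Delta^{\Delta+1}$. \qed

\end{document}
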